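\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,longtable,hyperref}
\parskip \medskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\GW}{\mathsf T}
\newcommand{\tf}{\mathfrak t}
\newcommand{\Ma}{\mathbf m_\alpha}
\newcommand{\hT}{\widehat T_n}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\wid}{wid}
\DeclareMathOperator{\TV}{TV}

\begin{document}
\title{Uniqueness and sphericity of the stable spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Archer, Carrance and M\'enard studied the random quadrangulations coded by labelled Bienaym\'e--Galton--Watson trees with stable offspring tails. They obtained subsequential scaling limits, and conjectured that every such limit is an explicit space, the stable sphere, and is a topological sphere. We prove both conjectures, for every critical aperiodic offspring distribution in the domain of attraction of a stable law of index $\alpha\in(1,2]$. We also show that the length of any rectifiable path in the limit is the total variation of its labels. The proof uses no re-rooting invariance of the maps. For $\alpha=2$ it gives a new proof that uniform quadrangulations converge to the Brownian sphere.
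\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we identify the scaling limit of the stable quadrangulations of Archer, Carrance and M\'enard \cite{ACMa}, and we determine its topology. These maps are the images of heavy-tailed labelled trees under the Cori--Vauquelin--Schaeffer (CVS) bijection.

Uniform labelled trees give uniform quadrangulations. For these, Le Gall \cite{LG07} constructed subsequential limits, Le Gall and Paulin \cite{LGP} showed that they are spheres, and Le Gall \cite{LG13} and Miermont \cite{Mie} proved uniqueness. These works rely on the fact that the distinguished vertex of the bijection is uniform in the map, so that what the labels say about distances to that vertex also holds at typical points. For stable trees, \cite{ACMa} proves tightness, shows that all limits have Hausdorff dimension $\frac{2\alpha}{\alpha-1}$, and bounds their volume fluctuations. It also shows that the distinguished vertex is \emph{not} typical, so the Brownian arguments do not carry over. Uniqueness and sphericity are left there as conjectures. Curien, Miermont and Riera \cite{CMR} have since proved uniqueness for a different model, maps with large faces, and they mention the present problem among those that remain.

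We now describe the model. Let $\mu$ be a critical aperiodic offspring distribution in the domain of attraction of a stable law of index $\alpha\in(1,2]$. Equivalently, the function
\[
\Psi(x)=\sum_{k\ge0}\mu(k)(1-x)^k-1+x
\]
is regularly varying at $0$ with index $\alpha$. Let $Y$ be centred, with values in $\{-1,0,1\}$ and variance $\sigma^2>0$. Let $\GW$ be a Bienaym\'e--Galton--Watson tree with offspring distribution $\mu$, with labels $\ell$ that vanish at the root and have i.i.d.\ increments distributed as $Y$ along the edges. Let $T_n$ be $\GW$ conditioned to have $n$ edges. The CVS bijection turns $T_n$ into a quadrangulation $M_n$, with graph distance $d_n$, uniform measure $\nu_n$ on its vertices, and root vertex $\rho_n$. The relevant scales are defined by
\[
\Psi(1/B_n)=1/n,\qquad b_n=n/B_n,\qquad \omega_n=\sigma\sqrt{b_n}.
\]

In the continuum, let $H$ be the normalised $\alpha$-stable height excursion and $Z$ the tip of the Brownian snake driven by $H$, both viewed on the circle $\Sp^1=\mathbb R/\mathbb Z$. For $f\in\{H,Z\}$, write $a\sim_f b$ if $f_a=f_b$ is the minimum of $f$ on one of the two arcs between $a$ and $b$. Set
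\[
D^\circ(a,b)=Z_a+Z_b-2\max\Big(\min_{[a,b]}Z,\ \min_{[b,a]}Z\Big),
\]
and let $D^*$ be the largest pseudo-distance that is bounded by $D^\circ$ and vanishes whenever $a\sim_H b$. The \textbf{stable sphere} is $\Ma=\Sp^1/\{D^*=0\}$, equipped with $D^*$, the image $\nu_\alpha$ of Lebesgue measure and the image $\rho_\alpha$ of $0$.

\begin{theorem}\label{thm:conv}
In distribution for the pointed Gromov--Hausdorff--Prokhorov topology,
\[
\big(M_n,\ \omega_n^{-1}d_n,\ \nu_n,\ \rho_n\big)\xrightarrow[n\to\infty]{}\big(\Ma,\ D^*,\ \nu_\alpha,\ \rho_\alpha\big).
\]
\end{theorem}

If $\alpha<2$ and $\mu([x,\infty))\sim cx^{-\alpha}$, then $\omega_n$ is asymptotic to a multiple of $n^{\frac{\alpha-1}{2\alpha}}$, and this is \cite[Conjecture 1.1]{ACMa}. The dimension and volume results of that paper therefore concern a single space. We do not sharpen their logarithmic exponents here. If $\mu$ is geometric and $Y$ is uniform, we recover the theorem of Le Gall and Miermont for quadrangulations, whose proofs we do not use.

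Our second result is the conjectured sphericity.

\begin{theorem}\label{thm:sphere}
Almost surely, $D^*(a,b)=0$ if and only if $a\sim_H b$ or $a\sim_Z b$, and $(\Ma,D^*)$ is homeomorphic to $\Sp^2$.
\end{theorem}

The proof of Theorem \ref{thm:conv} applies to all paths of finite length, and not only to geodesics. Note that $Z$ defines a $1$-Lipschitz function on $\Ma$. We write $\TV$ for total variation.

\begin{theorem}\label{thm:length}
Almost surely, every rectifiable path $\gamma$ in $\Ma$ has length $\TV(Z\circ\gamma)$.
\end{theorem}

The difficulty is to show that a discrete path cannot save distance by zigzagging at microscopic scales. We do this in three steps. First, a tree whose labels drop by $3r$ has a good chance of forcing a cost of order $r$ on every path that crosses it at intermediate labels. Second, we use such trees as barriers. A path of bounded length whose labels are monotone up to an error $\eta$ can be replaced by a chain of boundedly many $d^\circ$-steps (the discrete version of $D^\circ$). The cost of the chain exceeds the label difference by a small fraction of the length, plus $O(\eta\log\eta^{-1})$, and this holds for all such paths simultaneously. Third, a Lipschitz function splits into $R(\eta)$ pieces that are monotone up to $\eta$, with $\int_0 R(\eta)\,d\eta<\infty$. Hence $R(\eta)\,\eta\log\eta^{-1}\to0$ along a subsequence, and the errors vanish.

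We end with some comments on related work. The first step adapts the block renormalisation of Curien, Hutchcroft and Nachmias \cite{CHN} for causal maps. We apply it to the first-passage lines of the labels, a branching structure studied in \cite{LG18} and, for discrete snakes, in \cite{AM}. Bj\"ornberg, Curien and Stef\'ansson \cite{BCS} identified a glued metric with a minimal total variation for their stable shredded spheres, also without re-rooting. Their barriers are the large faces of the map, which are absent here. The use of Moore's theorem in Theorem \ref{thm:sphere} follows \cite{LGP}, in the form given in \cite{DMS}.

\textbf{Organisation.} Sections \ref{sec:snakes} and \ref{sec:discrete} collect the continuum and discrete background. Section \ref{sec:cross} contains the crossing estimate, and Section \ref{sec:straight} the estimate for almost monotone paths. We prove Theorems \ref{thm:conv} and \ref{thm:length} in Section \ref{sec:unique}, and Theorem \ref{thm:sphere} in Section \ref{sec:top}. Throughout, $c$ and $C$ denote positive constants that may change from line to line.

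\section{Background on stable trees and snakes}\label{sec:snakes}

We refer to \cite{DLG} for the construction of $H$, which we normalise by the branching mechanism $\lambda^\alpha$. The \textbf{stable tree} is $\T=\Sp^1/\!\sim_H$, with its usual distance and with projection $\pi:\Sp^1\to\T$. Given $H$, the process $Z$ is a Brownian motion indexed by $\T$ and started from $0$ at $\pi(0)$. In particular, almost surely, $Z$ is not constant on any non-trivial segment of $\T$. We also use the following known facts.
\begin{enumerate}[(S1)]
\item $Z$ is almost surely H\"older continuous on $\Sp^1$ for some deterministic positive exponent \cite[Lemma 6.1]{ACMb}.
\item The law of $(H,Z)$ is invariant under time reversal (by Theorem \ref{thm:marzouk} below and mirror symmetry), and under re-rooting $\T$ at the image of an independent uniform time \cite[Proposition 2.1]{ACMb}.
\item Almost surely, there is no $t\in(0,1)$ such that $H\ge H_t$ and $Z\ge Z_t$ on a right neighbourhood of $t$ \cite[Theorem 1.4]{ACMb}.
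\end{enumerate}
For $\alpha=2$ these facts are classical; see \cite[Lemma 2.2]{LG07} for (S3). Facts (S2) and (S3) are needed only for Theorem \ref{thm:sphere}, through the next lemma.

\begin{lemma}\label{lem:classes}
Almost surely, every $t\in\Sp^1$ is alone in its class for at least one of $\sim_H$ and $\sim_Z$.
\end{lemma}
\begin{proof}
Suppose that both classes of $t$ are non-trivial. Up to time reversal, $Z\ge Z_t$ on a right neighbourhood of $t$. Take $t'\ne t$ with $t'\sim_H t$. If we re-root at any time of the open arc $(t',t)$, the new height function attains its minimum over $[t,t']$ at $t$. So (S3) fails for a set of re-rooting times of positive measure. By (S2), this has probability zero.
\end{proof}

\section{Trees, maps and scaling limits}\label{sec:discrete}

\subsection{Labelled trees, links and walks}

A \textbf{labelled tree} is a plane tree with integer labels that change by at most $1$ along edges. Its corners are cyclically ordered by the contour, and an \textbf{arc} is an interval of corners, endpoints included. We write $[[x,y]]$ for the path from $x$ to $y$ in a tree. The \textbf{oscillation} of a function is its maximum minus its minimum. For vertices $x,y$ and an integer $s\ge1$, set
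\[
d^\circ(x,y)=\ell(x)+\ell(y)-2\max_A\min_A\ell+2,\qquad
d^s(x,y)=\min_{x=x_0,\dots,x_m=y}\ \sum_{i=1}^m\big(d^\circ(x_{i-1},x_i)+s\big),
\]
where $A$ ranges over the arcs joining a corner of $x$ and a corner of $y$. The penalty $s$ will bound the number of steps in a chain.

The vertices of $M_n$ are those of $T_n$ and one more vertex $v_*$. Each corner of $T_n$ is joined to the next corner with a smaller label, or to $v_*$ if there is none. The vertex $\rho_n$ is within distance $1$ of the root of $T_n$, and $d_n\le d^\circ$ \cite[Lemma 3.1]{LG07}.

It is convenient to work in the \textbf{planted tree} $\hT$, obtained by attaching an extra leaf in the root corner of $T_n$, with an independent label increment. The leaves of $\hT$ are its vertices of degree one. We compute $d^s$ in $\hT$, and we still have $d_n\le d^s$ on $T_n$.

A \textbf{link} between $x$ and $y$ is an arc joining a corner of $x$ and a corner of $y$ on which all labels are at least $\max(\ell(x),\ell(y))-2$. A \textbf{walk} is a sequence of vertices in which consecutive terms are joined by links. Repetitions are allowed, and labels change by at most $2$ at each step. We make three observations.
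\begin{enumerate}[(W1)]
\item A geodesic of $M_n$ between vertices of $T_n$ is a walk in $\hT$, once any visit to $v_*$ is replaced by a repetition of the previous vertex. Its labels change by at most $1$ at each step.
\item If the labels on an arc oscillate by at most $m$, its endpoints are joined by a walk with at most $2m+1$ steps through vertices of the arc. (Descend to the minimum from both ends.)
\item If $w\in[[x,y]]$, every walk from $x$ to $y$ uses a link containing a corner of $w$, and so visits a label at most $\ell(w)+2$.
\end{enumerate}

\subsection{Estimates for Bienaym\'e--Galton--Watson trees}

Let $S$ be the random walk with step distribution $\mu(\cdot+1)$, so that $\E e^{-\lambda S_1}=1+e^\lambda\Psi(1-e^{-\lambda})$. We write $|\cdot|$ for the number of vertices of a tree or forest. By the local limit theorem and the cyclic lemma, for large $m$,
\begin{equation}\label{eq:llt}
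\sup_j\Pb(S_m=j)\le\frac C{B_m},\qquad \Pb(S_m=-1)\ge\frac c{B_m},\qquad \Pb(|\GW|=m)\ge\frac c{mB_m}.
\end{equation}
Also $\E e^{-S_i/B_m}\le C$ for $i\le m$. If $S_m=-j$, one of the two halves of the walk has increment at most $-j/2$, and so $\Pb(S_m=-j)\le CB_m^{-1}e^{-j/(2B_m)}$. Therefore a forest $\mathcal F$ of $j$ independent copies of $\GW$ satisfies, uniformly in $j$,
\begin{equation}\label{eq:forest}
\Pb(|\mathcal F|=m)=\frac jm\,\Pb(S_m=-j)\le\frac Cm .
\end{equation}

The offspring numbers of $T_n$, in depth-first order, are a cyclic shift of an i.i.d.\ sequence conditioned on an event of probability at least $c/B_n$. Moreover, an arc with $m$ corners contains the first visits to at least $(m-1-\mathrm{diam}(\hT))/2$ cyclically consecutive vertices. A Chernoff bound gives the following for each $\delta>0$.
\begin{enumerate}
\item[(L)] Outside an event whose probability is summable in $n$, if $\mathrm{diam}(\hT)\le\delta n/4$, then every arc with at least $\delta n$ corners contains at least $\mu(0)\delta n/10$ leaves.
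\end{enumerate}

Although $M_n$ has no re-rooting invariance, the tree has one. The probability of a planted tree is proportional to $\prod_x\mu(\deg x-1)$, and $Y$ is symmetric. Write $\hT^u$ for $\hT$ replanted at the leaf $u$. Exchanging the two marked leaves shows that, for every $G\ge0$ that is invariant under shifts of the labels,
\begin{equation}\label{eq:reroot}
\E\sum_{u\text{ leaf}}G(\hT^u)=\E\big[\#\{\text{leaves}\}\,G(\hT)\big]\le(n+2)\,\E\, G(\hT).
\end{equation}

Let $\K$ be the labelled planted Kesten tree. It has an infinite spine $w_0,w_1,\dots$, where $w_0$ is a leaf with label $0$. Independently for $t\ge1$, with probability $\mu(i+j+1)$, the vertex $w_t$ is joined to the roots of $i$ independent copies of $\GW$ on its left and $j$ on its right. All label increments are independent copies of $Y$, and we write $\xi_t=\ell(w_t)$. Let $\K_t$ be the finite tree obtained by deleting the descendants of $w_t$. If $\widehat\GW$ is the planted version of $\GW$, comparing probabilities gives
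\begin{equation}\label{eq:spine}
\E\sum_{v}F(\widehat\GW,v)=\mu(0)\sum_{t\ge1}\E F(\K_t,w_t),
\end{equation}
where $v$ ranges over the leaves other than the planting leaf.

The \textbf{depth} $\dep(\tf)$ of a rooted labelled tree $\tf$ is its root label minus its minimal label. Set $q_r=\Pb(\dep(\GW)\ge r)$. The next lemma is a discrete counterpart of \cite[Theorem 1.2]{ACMb}.

\begin{lemma}\label{lem:depth}
We have $r^2\Psi(q_r)/q_r\to\sigma^2(\alpha+1)/(\alpha-1)^2$. Consequently:
\begin{enumerate}[(a)]
\item $q_r$ is regularly varying with index $-\frac2{\alpha-1}\le-2$. In particular $q_{3r}\ge cq_r$, and $q_r\le C(m/r)^{3/2}q_m$ for $r\ge m\ge1$.
\item For fixed $\eta>0$, the sequence $B_nq_{\lfloor\eta\omega_n\rfloor}$ is bounded.
\item For $t,r\ge1$, the probability that some tree on a given side of $w_t$ contains a label at most $\xi_t-r$ lies between $c/r^2$ and $C/r^2$. This event is independent of $\xi$.
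\end{enumerate}
\end{lemma}
\begin{proof}
For $r\ge1$ let $\bar q_r=\E q_{r+Y}$ and $e_r=q_r-q_{r+1}$. The branching property gives $q_r=\bar q_r-\Psi(\bar q_r)$. Hence $\bar q_r\sim q_r$ and
\[
\tfrac{\sigma^2}2(e_{r-1}-e_r)=\Psi(\bar q_r)=o(q_r).
\]
For every fixed $j$ we get $q_r\ge je_{r+j}=je_r-o(q_r)$, so $q_{r+1}\sim q_r$. Multiply the display by $e_{r-1}+e_r=q_{r-1}-q_{r+1}$, sum, and apply Karamata's theorem:
\[
e_r^2\sim\frac4{\sigma^2}\int_0^{q_r}\Psi(x)\,dx\sim\frac{4q_r\Psi(q_r)}{\sigma^2(\alpha+1)}.
\]
Thus $\int_{q_{r+1}}^{q_r}(x\Psi(x))^{-1/2}dx\to2/(\sigma\sqrt{\alpha+1})$. Summing again gives
\[
\frac{2r}{\sigma\sqrt{\alpha+1}}\sim\int_{q_r}^1\frac{dx}{\sqrt{x\Psi(x)}}\sim\frac2{\alpha-1}\sqrt{\frac{q_r}{\Psi(q_r)}},
\]
as claimed. Since $\Psi(x)/x$ is regularly varying with index $\alpha-1$ and equals $1/b_n$ at $1/B_n$, (a) and (b) follow by inversion and Potter's bounds \cite{BGT}. The probability in (c) is $1-\sum_{i,j}\mu(i+j+1)(1-\bar q_r)^i=\Psi(\bar q_r)/\bar q_r$.
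\end{proof}

\subsection{Subsequential limits}\label{sec:subseq}

For $a\in[0,1)$, let $x_n(a)$ be the vertex of $T_n$ visited at contour time $\lfloor2na\rfloor$.

\begin{theorem}[Special case of Theorem 1 in \cite{Mar}]\label{thm:marzouk}
In distribution for the uniform topology,
\[
\big(b_n^{-1}\,\mathrm{height}(x_n(a)),\ \omega_n^{-1}\ell(x_n(a))\big)_a\longrightarrow(H_a,Z_a)_a .
\]
\end{theorem}

As in \cite[Proposition 3.2]{LG07} and \cite[Section 3.5]{ACMa}, the bound $d_n\le d^\circ$ then shows that every subsequence has a further subsequence along which, jointly with the above,
\begin{equation}\label{eq:sub}
\omega_n^{-1}d_n(x_n(a),x_n(b))\longrightarrow D(a,b)\quad\text{uniformly},
\end{equation}
for some continuous pseudo-distance $D\le D^\circ$. Our task is to prove that $D=D^*$.

When these convergences hold almost surely, vertices at distance $o(b_n)$ in the tree have labels that differ by $o(\omega_n)$, uniformly. This follows by compactness, because $Z$ is a continuous function on $\T$.

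\section{Horizontal crossings}\label{sec:cross}

In this section we bound from below the length of a walk that crosses a tree while its labels stay in a fixed interval.

A \textbf{subtree} is a component obtained by deleting an edge, rooted at the endpoint of that edge. Its corners form an arc. We order the corners of any rooted tree $\tf$ linearly, starting and ending at the root. A \textbf{traversal} of $\tf$ is a walk $x_1,\dots,x_m$ in $\tf$, with $m\ge1$, such that:
\begin{itemize}
\item its links are intervals of the linear order;
\item all labels before some corner of $x_1$ are at least $\ell(x_1)-2$;
\item all labels after some corner of $x_m$ are at least $\ell(x_m)-2$.
\end{itemize}
For $r\ge3$, the \textbf{width} $\wid_r(\tf)\in[1,\infty]$ is the least number of terms in a traversal whose labels, measured from the root label, all lie in $[-2r,-r]$.

Let $W$ be an interval of integers. A subtree \textbf{spans} $W$ if its root label lies above $W$ and it contains a label smaller than $\min W-2$. No link between vertices with labels in $W$ can cover all the corners of such a subtree.

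\begin{lemma}\label{lem:sep}
\begin{enumerate}[(a)]
\item Suppose that the descendants of a vertex $w$ of $\tf$ form a subtree $\tf'$ spanning $W$, and that all ancestors of $w$ have labels above $W$. Then every traversal of $\tf$ with labels in $W$ contains a traversal of $\tf'$.
\item Let $\tf',\tf''$ be disjoint subtrees of a labelled tree that span $W$, and suppose that the path between their roots has labels above $W$. Let $A,A'$ be the two arcs formed by the remaining corners. Then every walk with labels in $W$, from a vertex with a corner in $A$ to a vertex with a corner in $A'$, contains a traversal of $\tf'$ or $\tf''$, possibly reversed.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A vertex with label in $W$ has all its corners before $\tf'$, or all in $\tf'$, or all after $\tf'$. As $\tf'$ spans $W$, the traversal does not start after $\tf'$, does not end before it, and has no link passing over it. Consider its first term that lies after $\tf'$, and the last earlier term that lies before $\tf'$, using the ends of the traversal if there are no such terms. The terms in between form a traversal of $\tf'$.

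(b) A vertex with label in $W$ has all its corners in just one of $A$, $A'$, $\tf'$, $\tf''$. Let $I$ be the complement of $A'$, and consider the first link of the walk that is not contained in $I$. Say that it leaves $I$ through the end belonging to $\tf'$. It cannot cover $\tf'$, so it starts in $\tf'$. Go back to the last earlier term outside $\tf'$. The link from that term is contained in $I$, so it enters $\tf'$ from the side of $A$. The terms in between form a traversal of $\tf'$ or its reversal.
\end{proof}

\begin{proposition}\label{prop:block}
There exist $c_1,c_2>0$ such that, for all $r\ge3$,
\begin{equation}\label{eq:block}
\Pb\big(\dep(\GW)\ge3r,\ \wid_r(\GW)\ge c_1r\big)\ge c_2q_r .
\end{equation}
Moreover,
\begin{equation}\label{eq:thin}
\lim_{\theta\downarrow0}\ \limsup_{r\to\infty}\ q_r^{-1}\,\Pb\big(\dep(\GW)\ge3r,\ \wid_r(\GW)<\theta r\big)=0 .
\end{equation}
\end{proposition}
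\begin{proof}
We adapt the renormalisation of \cite[Section 2]{CHN}. Set $c_2=\frac12\inf_rq_{3r}/q_r$. Let $\epsilon>0$, let $L\ge3$ be an integer, and for $r\ge12L$ set $m=\lfloor r/L\rfloor$. Suppose that \eqref{eq:block} holds at scale $m$ for some $c_1$. We claim that if $L\ge L(\epsilon)$, then
\begin{equation}\label{eq:renorm}
\Pb\Big(\dep(\GW)\ge3r,\ \wid_r(\GW)<\min\big(\tfrac1{8L},c_1\big)r\Big)\le C_0\epsilon q_r,
\end{equation}
where neither $L(\epsilon)$ nor $C_0$ depends on $c_1$, and $C_0$ does not depend on $\epsilon$.

Let $G_j$ count the vertices with label $-j$ whose strict ancestors all have larger labels. Given the tree stopped at these vertices, their subtrees are independent shifted copies of $\GW$. Stopping at the first $j\in[r/2,2r]$ with $G_j<\epsilon/q_r$, we obtain
\[
\Pb\big(\dep(\GW)\ge3r,\ G_j<\epsilon/q_r\text{ for some }j\in[r/2,2r]\big)\le\epsilon\, q_{\lceil r/2\rceil}.
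\]
Let $\mathcal J$ be the set of multiples of $\lfloor m/2\rfloor$ in $[r/2,2r]$; it has at most $12L$ elements. Given $G_j\ge\epsilon/q_r$, the number of the $G_j$ subtrees with $\dep\ge3m$ and $\wid_m\ge c_1m$ is binomial, with mean at least $\bar m=\epsilon c_2q_m/q_r\ge c\epsilon L^{3/2}$. It is smaller than $\bar m/2$ with probability at most $e^{-\bar m/8}$. Choose $L$ so large that $\bar m\ge4L$ and $12Le^{-\bar m/8}\le\epsilon$. Then, outside an event of probability at most $2\epsilon q_{\lceil r/2\rceil}\le C_0\epsilon q_r$, a tree of depth at least $3r$ has at least $2L$ such subtrees at each level $j\in\mathcal J$.

Consider a traversal of such a tree with labels in $[-2r,-r]$. If it has more than $m/4$ terms, it has at least $r/(8L)$. Otherwise its labels oscillate by at most $m/2$, so they lie in $[-j-2m,-j-m]$ for some $j\in\mathcal J$. By Lemma \ref{lem:sep}(a) it then traverses $2L$ disjoint subtrees, and it has at least $2Lc_1m\ge c_1r$ terms. This proves \eqref{eq:renorm}.

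Now take $\epsilon=c_2/C_0$, $L=L(\epsilon)$ and $c_1=1/(12L)$. For $r<12L$, \eqref{eq:block} holds because widths are at least $1$. For larger $r$ it follows from \eqref{eq:renorm} by induction. Once \eqref{eq:block} is known, \eqref{eq:renorm} with arbitrary $\epsilon$ gives \eqref{eq:thin}.
\end{proof}

\section{Almost monotone walks}\label{sec:straight}

We now show that the endpoints of an almost monotone walk are joined by a cheap chain. Let $\Phi(N,J)$ be the set of non-increasing $1$-Lipschitz functions $\phi$ on $[0,N]$, with $\phi(0)=0$, whose graphs consist of $J$ segments with endpoints in $\mathbb Z^2$. For $\lambda\in(0,1]$,
\begin{equation}\label{eq:entropy}
\#\Phi(N,J)\le\binom NJ\binom{2N}J\le\lambda^{-2J}e^{3\lambda N}.
\end{equation}
A pair of vertices $(x,y)$ has \textbf{type} $(N,J)$, at scale $s$ and with tolerance $\theta$, if one of the following holds.
\begin{enumerate}[(i)]
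\item There are $\phi\in\Phi(N,J)$ and a walk $x=x_0,\dots,x_{Ns}=y$ such that $j\mapsto\ell(x_j)-s\phi(j/s)$ oscillates by at most $\theta s$.
\item $N=J=1$ and the labels on $[[x,y]]$ oscillate by at most $\theta s$. In this case we set $\phi=0$.
\end{enumerate}

\begin{proposition}\label{prop:straight}
For every $\epsilon>0$ there is $C_\epsilon<\infty$ with the following property. For $n,k\ge1$ set $s=\lfloor2^{-k}\omega_n\rfloor$. Let $\mathcal B_{n,k}$ be the event that, for some $N$ and $J$, some pair $(x,y)$ in $\hT$ of type $(N,J)$, at scale $s$ and with tolerance $12$, violates
\begin{equation}\label{eq:straight}
d^s(x,y)\le\ell(x)-\ell(y)+s\big(\epsilon N+C_\epsilon(J+k)\big).
\end{equation}
Then
\[
\lim_{k_0\to\infty}\ \sup_{k_1\ge k_0}\ \limsup_{n\to\infty}\ \Pb\Big(\bigcup_{k_0\le k\le k_1}\mathcal B_{n,k}\Big)=0 .
\]
\end{proposition}

We first work in $\K$. For each $\phi$ we define an exploration that stays ahead of every walk following $\phi$, and that builds a chain as it goes. We then bound the cost of this chain, and finally return to $\hT$.

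\subsection{The exploration}

Fix an even integer $K>\max(30,2/c_1)$ and set $r=Ks$. A rooted tree is \textbf{blocking} if $\dep\ge3r$ and $\wid_r\ge c_1r$. Note that $c_1r>s+1$. Given $\phi\in\Phi(N,J)$, define
\[
h_i=s\lfloor\phi(i)\rfloor+\tfrac32r,\qquad W_i=[h_i-2r,\ h_i-r],\qquad 1\le i\le N.
\]
Then $h_i-h_{i+1}\in\{0,s\}$. If a walk from $w_0$ satisfies (i) with tolerance $13$, then $\ell(x_j)\in W_i$ for $(i-1)s\le j\le is$.

Two \textbf{fronts} start at $w_0$ and move away from it, one along each side of the contour of $\K$. The exploration has $N$ steps. During step $i$ there are two kinds of move.
\begin{itemize}
\item A \textbf{phase} starts with both fronts at a spine vertex with label $y\in(h_i-3r,h_i]$. They move together along the spine, to the first vertex with label $y-4r$ or $y+4r$. Accordingly, the phase ends \emph{downwards} or \emph{upwards}.
\item In an \textbf{advance}, one front follows its side of the contour. Whenever it meets a new vertex with label $h_i$ off the spine, it passes the whole subtree of descendants of that vertex at once. Such a subtree is a \textbf{trial}. The advance stops just after the first blocking trial, or on meeting a spine vertex with label $h_i$, whichever comes first. The second case is a \textbf{contact}.
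\end{itemize}
Step $i$ consists of applying the following rules repeatedly.
\begin{enumerate}[(1)]
\item If the fronts are together at a spine vertex with label at most $h_i-3r$, the step ends.
\item If they are together at a spine vertex with label in $(h_i-3r,h_i]$, run a phase.
\item Otherwise, advance the left front and then the right front. As soon as one of them makes a contact, put both fronts at the contact vertex. If both find a blocking trial, the step ends.
\end{enumerate}
Step $1$ starts with a phase from $w_0$. A phase that ends downwards is followed by (1), and one that ends upwards by (3). If step $i$ ends by (1), then step $i+1$ starts with (1) or (2). Advances terminate because $\xi$ is recurrent, and each phase ends downwards with probability $1/2$. So the number $P$ of phases is finite. Each use of (3) is followed by a phase or by the end of a step, so there are at most $2(N+P)$ advances.

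Labels change by at most $1$ along edges and $(h_i)$ is non-increasing. This gives the following invariant.
\begin{enumerate}
\item[(I)] During step $i$, every vertex passed by an advance since the last phase either has label greater than $h_i$, or belongs to a trial whose root label is at least $h_i$.
\end{enumerate}
In particular, a contact vertex lies ahead of both fronts.

Say that phase $p$ runs from $w_{t_p}$ to $w_{\tau_p}$. Call $w_t$ \textbf{marked} if some tree on its left contains a label at most $\xi_t-r$. Let $\chi_p$ be one plus the number of marked $w_t$ with $t_p\le t<\tau_p$. For an integer $L\ge1$ to be chosen later, let $\Theta$ be the number of trials with depth at least $Lr$. The \textbf{cost} of the exploration is
\[
X(\phi)=20r\sum_{p\le P}\chi_p+4Lr\,(P+\Theta).
\]
For every $\phi$, the time $\tau_1$ is the first time that $|\xi|=4r$. Note that $X(\phi)$ does not depend on the trees on the right of $w_1,\dots,w_{\tau_1-1}$.

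\begin{lemma}\label{lem:det}
Suppose that in $\K_t$ the pair $(w_0,w_t)$ satisfies (i) or (ii) with the function $\phi$ and tolerance $13$. Then, in $\K_t$,
\[
d^s(w_0,w_t)\le\ell(w_0)-\ell(w_t)+X(\phi).
\]
\end{lemma}
\begin{proof}
\textbf{Some phase visits $w_t$.} In case (ii) the first phase does. In case (i), suppose that none does. Since $\xi_t\in W_N$, we have $\xi_t<h_i$ for all $i$, so no advance reaches $w_t$ either. The whole exploration thus takes place in $\K_t$. Let $A_i$ be the arc containing $w_0$ and bounded by the fronts at the end of step $i$. If the fronts are together at a vertex, we exclude its corners from $A_i$. Let $A_0$ be the corner of $w_0$. These arcs increase and avoid $w_t$. We show by induction that all corners of $x_{is}$ lie in $A_i$, which contradicts $x_{Ns}=w_t$.

The walk $x_{(i-1)s},\dots,x_{is}$ starts in $A_{i-1}$ and has labels in $W_i$. If step $i$ ends by (1), the fronts are at a vertex with label smaller than $\min W_i-2$, and the walk cannot pass it, by (W3). Otherwise the step ends with two blocking trials rooted at label $h_i$, which lie outside $A_{i-1}$ and form the two ends of $A_i$. They span $W_i$, and by (I) the path between their roots has labels at least $h_i$. The walk has only $s+1<c_1r$ terms, so it traverses neither of them. By Lemma \ref{lem:sep}(b), all corners of $x_{is}$ lie in $A_i$.

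\textbf{The chain.} Define the \emph{excess} of a pair $(x,x')$ as $d^\circ(x,x')+s-\ell(x)+\ell(x')$. For any arc $A$ joining them, it is at most $2(\ell(x')-\min_A\ell)+2+s$. By telescoping, it suffices to find a chain from $w_0$ to $w_t$ with total excess at most $X(\phi)$.

Within phase $p$, use its first vertex, its marked vertices, and its last vertex (or $w_t$, where we stop). If the phase starts at label $y$, consecutive points are joined by arcs on the left with labels at least $y-5r$. This gives at most $\chi_p$ pairs, each with excess at most $20r$.

If phase $p$ ends downwards, the next phase starts at the same vertex. If it ends upwards, the next phase starts at a contact made by one of the fronts. Follow that front. Use the roots of its trials of depth at least $Lr$, and then the contact vertex. If one of these points is found during step $i$, it has label $h_i$. By (I), it is joined to the previous point by an arc with labels greater than $h_i-Lr$. Each of these pairs thus has excess at most $4Lr$, and there are at most $P+\Theta$ of them in total.
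\end{proof}

\subsection{Tail estimates for the cost}

\begin{lemma}\label{lem:cost}
For every $\epsilon>0$ there are $L$ and $C$ such that, for all $s$, all $\phi\in\Phi(N,J)$ and all $z\ge1$,
\[
\Pb\big(X(\phi)>s(\epsilon N+Cz)\big)\le4e^{-z}.
\]
\end{lemma}
\begin{proof}
The main point is that phases are rare. After a phase, the time until the next one has, in effect, infinite mean. Let $L'$ be another large integer.

\textbf{Phases.} Let phase $p$ start at label $y$. If it ends downwards, set $\tau_p'=\tau_p$ and $\Lambda_p=0$. Otherwise let $\tau'_p$ be the first time after $\tau_p$ that $\xi=y+3r$. In this case let $\Lambda_p$ be the largest $j\ge1$ such that, on each side of the spine, a tree attached to some $w_t$ with $\tau_p\le t<\tau'_p$ contains a label at most $y-jr$. Set $\Lambda_p=0$ if there is no such $j$.

Each $t_p$ is a stopping time for the filtration generated at time $t$ by $\xi_0,\dots,\xi_t$ and the trees attached to $w_1,\dots,w_{t-1}$. Also $\tau'_p\le t_{p+1}$, because $y+3r$ exceeds the current $h_i$ and all later ones. The pairs $(\chi_p,\Lambda_p)$ are therefore the first terms of an i.i.d.\ sequence, except that $\chi_1$ is stochastically smaller because $w_0$ carries no trees.

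The variable $(\tau_p-t_p)/r^2$ has an exponential tail, uniformly in $r$. By Lemma \ref{lem:depth}(c), so does $\chi_p$. We also claim that
\begin{equation}\label{eq:Lambda}
\Pb(\Lambda_p\ge j)\ge c/j,\qquad j\ge1 .
\end{equation}
Indeed, with probability at least $1/(10j)$ the phase ends upwards and $\xi$ then reaches $y+5jr$ before $y+3r$. With probability at least $c$ it then stays within $jr$ of $y+5jr$ for $2(jr)^2$ steps. By Lemma \ref{lem:depth}(c), with probability at least $c$, the first half of these vertices carries on the left, and the second half on the right, a tree that reaches $7jr$ below its point of attachment. This proves \eqref{eq:Lambda}, and hence $\E[\Lambda_p\wedge L']\ge2\kappa$, where $\kappa=c\log L'$.

\textbf{Trials.} When the root of a trial is found, nothing has been revealed about its descendants. The successive trials, with labels shifted, are therefore the first terms of an i.i.d.\ sequence of copies of $\GW$. Cut this sequence into \emph{rounds}, each ending with a blocking tree. An advance never goes beyond the current round, so all trials lie in the first $2(N+P)$ rounds.

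Let $U_j$ be the sum of $\lfloor\dep/r\rfloor\wedge L'$ over round $j$, and let $V_j$ be the number of trees of depth at least $Lr$ in round $j$. By Wald's identity, \eqref{eq:block} and Lemma \ref{lem:depth}(a),
\[
\E U_j\le\sum_{i\ge1}\frac{q_{ir}}{c_2q_r}\le C,\qquad \E V_j\le\frac{q_{Lr}}{c_2q_r}\le CL^{-3/2},
\]
where $C$ does not depend on $L$ or $L'$. The number of trees of depth at least $r$ in a round is geometric with success probability at least $c_2$. So $U_j$ and $V_j$ have exponential tails, uniformly in $r$.

\textbf{Counting phases.} Let $p<P$ with $\Lambda_p\ge1$, and say that phases $p$ and $p+1$ occur during steps $i$ and $i'$. The front that makes the contact between them has passed a vertex with label at most $h_i-\Lambda_pr$. By (I), this vertex has label greater than $h_{i'}$ or lies in a trial with root label at least $h_{i'}$. Hence
\[
\Lambda_p\wedge L'\le\frac{h_i-h_{i'}}r+1+\sum\big(\lfloor\dep/r\rfloor\wedge L'\big),
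\]
where the sum is over the trials between the two phases. Summing over $p$ gives
\begin{equation}\label{eq:count}
\sum_{p<P}\Lambda_p\wedge L'\le N+P+\sum_{j\le2(N+P)}U_j .
\end{equation}

\textbf{Conclusion.} Choose $C_1\ge1$, independent of $r,L,L'$, so that $\E\chi_p$, $\E U_j$ and $L^{3/2}\E V_j$ are at most $C_1/2$. The variables
\[
\chi_p-C_1,\qquad U_j-C_1,\qquad V_j-C_1L^{-3/2},\qquad \kappa-\Lambda_p\wedge L'
\]
have uniformly negative means and uniform exponential tails. So there is $\vartheta>0$, independent of $r$, such that each of them, say $\zeta$, satisfies $\E e^{\vartheta\zeta}\le1$. By the maximal inequality for supermartingales, with probability at least $1-4e^{-z}$, all partial sums of the four sequences are at most $z'=z/\vartheta$. On this event \eqref{eq:count} yields
\[
(P-1)\kappa-z'\le(1+2C_1)(N+P)+z' .
\]
If $L'$ is so large that $\kappa\ge2(1+2C_1)$, it follows that $P\le2+CN/\kappa+Cz'$. Since $\Theta\le\sum_{j\le2(N+P)}V_j$, we get
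\[
X(\phi)\le Cr\big(LP+L^{-1/2}N+Lz'\big)\le CKs\big((L/\kappa+L^{-1/2})N+L(1+z')\big),
\]
with $C$ independent of $L$ and $L'$. Choose first $L$ and then $L'$ large.
\end{proof}

\subsection{Proof of Proposition \ref{prop:straight}}

\begin{proof}[Proof of Proposition \ref{prop:straight}]
\textbf{A union bound over $\phi$.} Let $C$ be given by Lemma \ref{lem:cost} for $\epsilon/2$, and set $\lambda=\min(1,\epsilon/(8C))$. Apply that lemma with $z+4\lambda N+(1+2\log\lambda^{-1})J$ in place of $z$, and sum using \eqref{eq:entropy}. We obtain $C'\ge1$ such that the event
\[
\mathcal E_z=\big\{X(\phi)>s(\epsilon N+C'(J+z))\text{ for some }N,\ J\text{ and }\phi\in\Phi(N,J)\big\}
\]
satisfies $\Pb(\mathcal E_z)\le C'e^{-z}$ for all $z\ge1$.

\textbf{A regularity event.} By (S1), we can fix an integer $\Gamma$ such that $Z$ is H\"older continuous with an exponent greater than $1/\Gamma$. Set $\delta=2^{-\Gamma k}$ and $z=(3\Gamma+2)k$. Let $\mathcal G_{n,k}$ be the event that in $\hT$:
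\begin{itemize}
\item the labels oscillate by at most $s/10$ on every arc with at most $4\delta n$ corners;
\item the diameter is at most $2^kb_n$;
\item every arc with at least $\delta n$ corners contains at least $\mu(0)\delta n/10$ leaves.
\end{itemize}
By Theorem \ref{thm:marzouk} and (L), the limit in the proposition holds with $\mathcal G_{n,k}^c$ in place of $\mathcal B_{n,k}$. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\limsup_{n\to\infty}\Pb(\mathcal G_{n,k}\cap\mathcal B_{n,k})\le C2^{-k}.
\end{equation}
We fix $k$ and take $n$ large, so that in particular $2^kb_n\le\delta n/4$.

\textbf{One violation gives many.} Call a pair of leaves $(u,v)$ \emph{bad} if it has some type $(N,J)$ with tolerance $13$ and
\[
d^s(u,v)>\ell(u)-\ell(v)+s\big(\epsilon N+C'(J+z)\big).
\]
Suppose that $\mathcal G_{n,k}$ holds and that $(x,y)$, of type $(N,J)$, violates \eqref{eq:straight}. Let $u$ and $v$ be leaves within $\lceil\delta n\rceil$ corners of given corners of $x$ and $y$ respectively. In case (i), use (W2) to extend the walk by $s$ steps at each end, and extend $\phi$ by constants. Then $(u,v)$ has type $(N+2,J+2)$ with tolerance $13$. In case (ii) it has type $(1,1)$ with tolerance $13$, because the vertices of $[[u,x]]$ have corners on any arc joining $u$ and $x$, and likewise for $[[y,v]]$. Moreover $d^s(x,u)\le2s$ and $d^s(y,v)\le2s$. So if $C_\epsilon$ is large enough, all these pairs are bad. There are at least $c\delta^2n^2$ of them.

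For a pair of leaves $(u,v)$, follow $[[u,v]]$ from $u$ until the label has changed by $4r$ or $v$ is reached. Let $\mathcal R$ be the forest attached to the right of this path, strictly before its endpoint. On $\mathcal G_{n,k}$, every bad pair has $|\mathcal R|\ge\delta n$. Indeed, otherwise the right side of the path is an arc with at most $4\delta n$ corners, so its labels oscillate by at most $s/10$. The path then ends at $v$, and $d^s(u,v)\le\ell(u)-\ell(v)+2s$.

\textbf{The first moment.} By Lemma \ref{lem:det}, if $(w_0,w_t)$ is bad in $\K_t$ then $\mathcal E_z$ holds. Condition on the whole of $\K$ except for the shapes and labels of the trees of $\mathcal R$. This determines $\mathcal E_z$, and the event $\{|\K_t|=n+2\}$ then prescribes the value of $|\mathcal R|$. By \eqref{eq:forest},
\[
\Pb\big(\mathcal E_z,\ |\K_t|=n+2,\ |\mathcal R|\ge\delta n\big)\le\frac{Ce^{-z}}{\delta n}.
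\]
We now count the bad pairs that have $|\mathcal R|\ge\delta n$ and tree distance at most $2^kb_n$. By \eqref{eq:reroot}, \eqref{eq:spine} and \eqref{eq:llt},
\[
c\delta^2n^2\,\Pb(\mathcal G_{n,k}\cap\mathcal B_{n,k})\le\frac{n+2}{\Pb(|\GW|=n+1)}\cdot2^kb_n\cdot\frac{Ce^{-z}}{\delta n}\le C2^k\delta^{-1}e^{-z}n^2 .
\]
Our choices of $\delta$ and $z$ give \eqref{eq:goal}.
\end{proof}

\section{Uniqueness of the limit}\label{sec:unique}

\subsection{Cutting a Lipschitz function into almost monotone pieces}

Let $g$ be $1$-Lipschitz on $[0,\infty)$ and constant on $[\lambda,\infty)$, for some $\lambda>0$. Set $g_k(t)=2^kg(2^{-k}t)$ and $N_k=\lceil2^k\lambda\rceil$.

\begin{lemma}\label{lem:lip}
For each $k$, we can divide $[0,N_k]$ into $R_k$ intervals with integer endpoints so that the following hold. On each interval, read in one of its two directions, $g_k$ differs from an element of some $\Phi(N,J)$ by a function of oscillation at most $10$. If $J_k$ is the sum of the corresponding values of $J$, then
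\[
\liminf_{k\to\infty}\,2^{-k}(J_k+kR_k)=0 .
\]
\end{lemma}
\begin{proof}
A \emph{rise} of size $\eta$ is a pair $t<t'$ with $g(t')-g(t)\ge\eta$, and a \emph{fall} is defined similarly. Let $R(\eta)$ be the largest number of intervals with disjoint interiors that each contain both a rise and a fall of size $\eta$. We first prove a form of the classical relation between oscillation counts and total variation:
\begin{equation}\label{eq:pers}
\int_0^\infty R(\eta)\,d\eta\le\TV(g).
\end{equation}
Let $v_m$ be the maximum of $\sum_i|g(t_i)-g(t_{i-1})|$ over $0=t_0\le\dots\le t_m=\lambda$. If $R(\eta)\ge m$, one of the $m$ intervals has no point of an optimal subdivision in its interior, so it lies in some $[t_{i-1},t_i]$. Insert its fall if $g(t_i)\ge g(t_{i-1})$, and its rise otherwise. This shows that $v_{m+2}\ge v_m+2\eta$. So the integral, which equals $\sum_{m\ge1}\sup\{\eta:R(\eta)\ge m\}$, is at most $\frac12\sum_m(v_{m+2}-v_m)\le\TV(g)$.

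Divide $[0,N_k]$ greedily from the left into maximal intervals with integer endpoints on which $g_k$ does not have both a rise and a fall of size $2$. Every interval but the last has both once it is extended by one unit. Hence $R_k\le2R(2^{1-k})+1$, and \eqref{eq:pers} gives $\sum_k2^{-k}R_k<\infty$. As $\sum_k1/k=\infty$, we conclude that $\liminf_k k2^{-k}R_k=0$.

It remains to arrange that $J_k=o(2^k)$. Fix an integer $L$, and call a block $[jL,(j+1)L]$ \emph{straight} if $g_k$ is within $1$ of an affine function on it. On any other block, $g_k'$ is at $L^1$-distance more than $1$ from its average. Block averages of $g'$ converge to $g'$ in $L^1$ as the mesh tends to $0$, so only $o(2^k)$ blocks are not straight.

Take one of the $R_k$ intervals, and read it in a direction in which it has no rise of size $2$. The running minimum $m$ of $g_k$ is then within $2$ of $g_k$. Let $\phi$ interpolate $\lfloor m\rfloor$ linearly between the following points: the ends of the interval, the multiples of $L$, and the integers in blocks that are not straight. Then $|\phi-g_k|\le3$ at these points, and $|\phi-g_k|\le5$ throughout. After a translation, $\phi$ belongs to some $\Phi(N,J)$. In total $J_k\le N_k/L+R_k+o(2^k)$, and we let $L$ tend to infinity slowly with $k$.
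\end{proof}

\subsection{Identification of the metric}

Take a subsequence along which \eqref{eq:sub} holds. After a further extraction, the indicators of the events $\mathcal B_{n,k}$, for all $k$ and all rational $\epsilon>0$, converge jointly with it. By Skorokhod's theorem, we may assume that all these convergences are almost sure. \emph{We work in this setting for the rest of the paper.} By Proposition \ref{prop:straight}, almost surely:
\begin{enumerate}
\item[($\star$)] for every rational $\epsilon>0$ and every large enough $k$, the event $\mathcal B_{n,k}$ fails for all large $n$.
\end{enumerate}

\begin{proposition}\label{prop:var}
Almost surely, the following holds for all $a,b\in\Sp^1$. Suppose that, along a subsequence, $\gamma_n$ is a walk from $x_n(a)$ to $x_n(b)$ with $O(\omega_n)$ steps, prolonged by repeating its last vertex. Suppose also that $t\mapsto\omega_n^{-1}\ell(\gamma_n(\lfloor t\omega_n\rfloor))$ converges uniformly to a $1$-Lipschitz function $g$. Then $D^*(a,b)\le\TV(g)$.
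\end{proposition}
\begin{proof}
Choose $\lambda$ so that $\gamma_n$ has at most $(\lambda-1)\omega_n$ steps, and apply Lemma \ref{lem:lip}. Fix $\epsilon$ and a large $k$, and let $s=\lfloor2^{-k}\omega_n\rfloor$. Multiplying the subdivision by $s$ cuts $\gamma_n$ into $R_k$ walks. For large $n$, each of them, read in the appropriate direction, satisfies (i) with tolerance $12$. Apply \eqref{eq:straight} to each and sum. This gives
\begin{equation}\label{eq:sum}
\limsup_n\ \omega_n^{-1}d^s(x_n(a),x_n(b))\le\TV(g)+2^{-k}\big(\epsilon N_k+C_\epsilon(J_k+kR_k)\big).
\end{equation}
Each step of a chain costs at least $s$, so the optimal chains have a bounded number of steps. Along a subsequence, this number is constant and the rescaled endpoints of all the arcs used converge in $\Sp^1$. Two corners of the same vertex converge to $\sim_H$-equivalent points, and the minimal labels on the arcs converge to the corresponding minima of $Z$. The left side of \eqref{eq:sum} is therefore at least $D^*(a,b)$. Letting $k\to\infty$ along the sequence given by Lemma \ref{lem:lip}, we get $D^*(a,b)\le\TV(g)+\epsilon\lambda$. Finally let $\epsilon\to0$.
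\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
If $a\sim_Hb$, the path $[[x_n(a),x_n(b)]]$ has length $o(b_n)$, so its labels oscillate by $o(\omega_n)$. Its endpoints thus have type $(1,1)$. By ($\star$) and $d_n\le d^s$, we have $D(a,b)\le Ck2^{-k}$ for all large $k$, so $D(a,b)=0$. Together with $D\le D^\circ$, this gives $D\le D^*$.

Conversely, let $\gamma_n$ be the walk given by (W1) for a geodesic from $x_n(a)$ to $x_n(b)$. By the Arzel\`a--Ascoli theorem, its rescaled labels converge along a subsequence to a $1$-Lipschitz function $g$ that is constant after time $D(a,b)$. By Proposition \ref{prop:var},
\[
D^*(a,b)\le\TV(g)\le D(a,b).
\]
So $D=D^*$ for every subsequential limit, and \eqref{eq:sub} holds in distribution along the full sequence, with limit $D^*$.

The correspondence that pairs $x_n(a)$ with the image of $a$ in $\Ma$ then has vanishing distortion. The vertex $v_*$ is adjacent to $T_n$, and $\rho_n$ is within distance $1$ of $x_n(0)$. Finally, the $j$th vertex in depth-first order is first visited at contour time $2j+o(n)$, uniformly in $j$. So $\nu_n$ and $\nu_\alpha$ can be coupled so that the two points are asymptotically close. This proves the theorem.
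\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:length}]
Parametrise $\gamma$ by arc length on $[0,\lambda]$. Lift the points $\gamma(j\lambda/m)$, $0\le j\le m$, to $\Sp^1$, and join the corresponding vertices of $M_n$ by geodesics. Since $D=D^*$, we can pad each geodesic by repetitions so that it has $(\lambda/m+o(1))\omega_n$ steps. Letting $m$ tend to infinity slowly with $n$, we obtain walks whose rescaled labels converge to $Z\circ\gamma$. Proposition \ref{prop:var} gives $D^*(\gamma(0),\gamma(\lambda))\le\TV(Z\circ\gamma)$. Applying this to the pieces of any subdivision shows that the length of $\gamma$ is at most $\TV(Z\circ\gamma)$. The reverse inequality holds because $Z$ is $1$-Lipschitz.
\end{proof}

\section{Topology of the stable sphere}\label{sec:top}

\subsection{Points at distance zero}

For $\eta,\delta,\theta>0$, set $r_n=\lfloor\eta\omega_n\rfloor$. Call a rooted tree \textbf{thin} if it has at most $(1-\delta)n$ vertices, $\dep\ge3r_n$ and $\wid_{r_n}<\theta r_n$. Let $Q_n(\eta,\delta,\theta)$ be the number of pairs $(u,\tf)$, where $u$ is a leaf of $\hT$ and $\tf$ is a thin subtree that does not contain $u$.

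\begin{lemma}\label{lem:thin}
Almost surely, $\inf_{\theta>0}\liminf_n Q_n(\eta,\delta,\theta)/(nb_n)=0$ for all rational $\eta,\delta>0$.
\end{lemma}
\begin{proof}
Let $\tf$ be a labelled tree with at most $(1-\delta)n$ vertices. By the cyclic lemma and \eqref{eq:llt}, the expected number of vertices of $T_n$ whose subtree of descendants is a shifted copy of $\tf$ equals
\[
(n+1)\,\Pb(\GW=\tf)\,\frac{\Pb(S_{n+1-|\tf|}=0)}{\Pb(S_{n+1}=-1)}\le C_\delta\,n\,\Pb(\GW=\tf).
\]
With \eqref{eq:reroot}, this gives $\E Q_n/(nb_n)\le C_\delta B_n\Pb(\GW\text{ is thin})$. By \eqref{eq:thin} and Lemma \ref{lem:depth}(b), the limit superior of the right side tends to $0$ with $\theta$. Fatou's lemma concludes.
\end{proof}

\begin{proposition}\label{prop:zero}
Almost surely, $D^*(a,b)=0$ implies $a\sim_Hb$ or $a\sim_Zb$.
\end{proposition}
\begin{proof}
Suppose that $D^*(a,b)=0$ and $\pi(a)\ne\pi(b)$, and set $z=Z_a=Z_b$. By (W1) there are walks $\gamma_n$ from $x_n(a)$ to $x_n(b)$ with $o(\omega_n)$ steps. Their labels lie in an interval $W^{(n)}$ whose endpoints are both $(z+o(1))\omega_n$. By (W3), $Z\ge z$ on $[[\pi(a),\pi(b)]]$. As $Z$ is not constant on this segment, it contains a non-trivial subsegment $[[x,y]]$ with $Z_x=Z_y=z$ and $Z>z$ in the interior. Each of the arcs $[a,b]$ and $[b,a]$ contains a subarc that joins a preimage of $x$ and a preimage of $y$, and whose interior codes only the interior of $[[x,y]]$ and subtrees attached to that interior. We claim that $Z\ge z$ on one of these two subarcs.

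Suppose not, and choose times $t'$ and $t''$, one in each subarc, with $Z_{t'}<z$ and $Z_{t''}<z$. Their branches leave $[[x,y]]$ at interior points $x'$ and $x''$. Take a rational $\eta>0$ such that $Z>z+4\eta$ on $[[x',x'']]$ and $Z_{t'},Z_{t''}<z-4\eta$.

For large $n$, the vertices $x_n(t')$ and $x_n(t'')$ lie on opposite sides of $[[x_n(a),x_n(b)]]$. The part of this path between their two branches has labels greater than $(z+3\eta)\omega_n$. Follow each branch to its first vertex with label $\lfloor(z+2\eta)\omega_n\rfloor$. These two vertices are the roots of subtrees that satisfy the hypotheses of Lemma \ref{lem:sep}(b) for $W^{(n)}$. So $\gamma_n$ traverses one of them, say the subtree $\tf'$ containing $x_n(t')$.

Follow the branch from the root of $\tf'$ towards $x_n(t')$ until the label first drops below $(z+1.2\eta)\omega_n$. By the last remark of Section \ref{sec:subseq}, we meet at least $c'b_n$ vertices $w$ with $\ell(w)/\omega_n\in[z+1.2\eta,z+1.8\eta]$, where $c'>0$ is random but does not depend on $n$. The subtree of descendants in $\tf'$ of each such $w$ has depth at least $3r_n$. We have $W^{(n)}\subset\ell(w)+[-2r_n,-r_n]$, so by Lemma \ref{lem:sep}(a) this subtree has $\wid_{r_n}=o(r_n)$.

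By continuity of $Z$, an arc of order $n$ corners around contour time $\lfloor2na\rfloor$ avoids the root of $\tf'$, and hence avoids $\tf'$. By (L) and the Borel--Cantelli lemma, it contains at least $c''n$ leaves, for a random $c''>0$. Thus, for any rational $\delta<c''$ and every $\theta>0$, we have $Q_n(\eta,\delta,\theta)\ge c'c''nb_n$ for all large $n$. This contradicts Lemma \ref{lem:thin} and proves the claim.

The endpoints of the subarc on which $Z\ge z$ are distinct and $\sim_Z$-equivalent. By Lemma \ref{lem:classes}, each is alone in its $\sim_H$-class. Interior points of $[[\pi(a),\pi(b)]]$ have at least two preimages, so these endpoints must be $a$ and $b$. Hence $a\sim_Zb$.
\end{proof}

\subsection{Sphericity}

We use Moore's theorem \cite{Moo} in the following form. If $F$ is a continuous map from $\Sp^2$ onto a Hausdorff space with more than one point, and every fibre of $F$ is connected with connected complement, then that space is homeomorphic to $\Sp^2$.

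\begin{proof}[Proof of Theorem \ref{thm:sphere}]
The first assertion follows from Proposition \ref{prop:zero}, the converse implication being clear.

Realise the sphere as $\Sp^1\times[0,1]$ with each boundary circle collapsed to a pole. Set $f_1=\beta H$ and $f_2=1-\beta(Z-\min Z)$, with $\beta>0$ so small that $\max f_1<\min f_2$. For $t\in\Sp^1$, let $E_t$ be the union of three sets:
\begin{itemize}
\item the vertical segment $\{t\}\times[f_1(t),f_2(t)]$;
\item the component of $t$ in $\{f_1\ge f_1(t)\}$, placed at height $f_1(t)$;
\item the component of $t$ in $\{f_2\le f_2(t)\}$, placed at height $f_2(t)$.
\end{itemize}
These sets cover the sphere, and $E_t$ meets $E_{t'}$ only if $t\sim_Ht'$ or $t\sim_Zt'$. Sending $E_t$ to the image of $t$ in $\Ma$ therefore defines a surjection $F$. The set $\{(w,t):w\in E_t\}$ is compact, so $F$ has a closed graph and is continuous.

By Lemma \ref{lem:classes} and the first assertion, each class of $\{D^*=0\}$ is a class of one of $\sim_H,\sim_Z$ whose elements are all alone for the other. The corresponding fibre of $F$ is thus a horizontal arc, or a point, with a closed family of vertical segments attached on one side. At most one of these segments reaches the opposite pole. Sliding along the segments shows that the fibre is contractible. It is therefore connected, and its complement is connected by Alexander duality. Moore's theorem applies.
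\end{proof}

\addcontentsline{toc}{section}{Table of notation}
\section*{Table of notation}
\begin{longtable}{p{3.3cm}p{11.5cm}}
$\GW$, $T_n$, $\hT$ & labelled tree, conditioned to have $n$ edges, and planted\\
$\K$, $\K_t$, $w_t$, $\xi_t$ & Kesten tree, its truncation, its spine and the spine labels\\
$B_n$, $b_n$, $\omega_n$ & scales of the walk $S$, of heights, and of labels and distances\\
$d_n$, $d^\circ$, $d^s$ & graph distance, its bound by labels, and the penalised chain distance\\
$\dep$, $q_r$, $\wid_r$ & depth, its tail, and width\\
$\Phi(N,J)$, $h_i$, $W_i$ & monotone profiles, and the associated levels and windows\\
$P$, $X(\phi)$ & number of phases and cost of the exploration\\
$H$, $Z$, $\T$, $\pi$ & height process, snake, stable tree and projection\\
$D^\circ$, $D^*$, $D$ & label bound, metric of $\Ma$, and a subsequential limit of $\omega_n^{-1}d_n$
\end{longtable}

\addcontentsline{toc}{section}{References}
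\begin{thebibliography}{ACM24b}
\bibitem[ACM24a]{ACMa} E. Archer, A. Carrance and L. M\'enard. Stable quadrangulations and stable spheres. arXiv:2405.05677, 2024.
\bibitem[ACM24b]{ACMb} E. Archer, A. Carrance and L. M\'enard. Some properties of stable snakes. arXiv:2403.15275, 2024.
\bibitem[AM26]{AM} A. Aurillard and M. Mourichoux. Subordination of discrete snakes. arXiv:2610.02115, 2026.
\bibitem[BCS22]{BCS} J. Bj\"ornberg, N. Curien and S. \"O. Stef\'ansson. Stable shredded spheres and causal random maps with large faces. \emph{Ann. Probab.} 50, 2022.
\bibitem[BGT87]{BGT} N. H. Bingham, C. M. Goldie and J. L. Teugels. \emph{Regular variation}. Cambridge University Press, 1987.
\bibitem[CHN20]{CHN} N. Curien, T. Hutchcroft and A. Nachmias. Geometric and spectral properties of causal maps. \emph{J. Eur. Math. Soc.} 22, 2020.
\bibitem[CMR25]{CMR} N. Curien, G. Miermont and A. Riera. The scaling limit of planar maps with large faces. arXiv:2501.18566, 2025.
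\bibitem[DLG02]{DLG} T. Duquesne and J.-F. Le Gall. Random trees, L\'evy processes and spatial branching processes. \emph{Ast\'erisque} 281, 2002.
\bibitem[DMS21]{DMS} B. Duplantier, J. Miller and S. Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427, 2021.
\bibitem[LG07]{LG07} J.-F. Le Gall. The topological structure of scaling limits of large planar maps. \emph{Invent. Math.} 169, 2007.
\bibitem[LG13]{LG13} J.-F. Le Gall. Uniqueness and universality of the Brownian map. \emph{Ann. Probab.} 41, 2013.
\bibitem[LG18]{LG18} J.-F. Le Gall. Subordination of trees and the Brownian map. \emph{Probab. Theory Related Fields} 171, 2018.
\bibitem[LGP08]{LGP} J.-F. Le Gall and F. Paulin. Scaling limits of bipartite planar maps are homeomorphic to the 2-sphere. \emph{Geom. Funct. Anal.} 18, 2008.
\bibitem[Mar20]{Mar} C. Marzouk. Scaling limits of discrete snakes with stable branching. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56, 502--523, 2020.
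\bibitem[Mie13]{Mie} G. Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. \emph{Acta Math.} 210, 2013.
\bibitem[Moo25]{Moo} R. L. Moore. Concerning upper semi-continuous collections of continua. \emph{Trans. Amer. Math. Soc.} 27, 1925.
\end{thebibliography}

\end{document}
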